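\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\M}{{\cal M}}
\newcommand{\A}{{\cal A}}
\newcommand{\G}{{\cal G}}
\newcommand{\LL}{{\cal L}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\sgn}{\mathop{\rm sgn}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[\hskip\labelsep
{\it #1.}]}{\hfill$\Box$\end{trivlist}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Soliton resolution for generic solutions of the
Kadomtsev--Petviashvili I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study real solutions of the KP-I equation in the plane,
$$(u_t+6uu_x+u_{xxx})_x=3u_{yy}.$$
For an open dense set of finite energy data in the scale invariant space
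$\dot H^{-1/2,0}$, with no restriction on size, we show that the solution
is asymptotic to a finite sum of lumps and a free wave. In particular, the
lump is asymptotically stable.
\end{abstract}

The subject of this paper is the large time behavior of real solutions of
the KP-I equation
\begin{equation}\label{kp}
u_t=Lu+F(u),\qquad Lu=-u_{xxx}+3\partial_x^{-1}u_{yy},\quad
F(u)=-3\partial_x(u^2),
\end{equation}
in the plane. For $\Im\lambda>0$ and $\gamma\in\C$, this equation has the
solution
$$
Q_{\lambda,\gamma}(t)=2\partial_x^2\log\left(|x-2\lambda y+12\lambda^2t
-\gamma|^2+(2\Im\lambda)^{-2}\right),
$$
which is called a lump and travels with velocity
$(12|\lambda|^2,12\Re\lambda)$. Lumps were found by Manakov, Zakharov,
Bordag, Its and Matveev \cite{MZBIM}. The formal scattering theory of
Manakov \cite{Ma} and of Fokas and Ablowitz \cite{FA} suggests that a
general solution breaks up into finitely many lumps and a solution of the
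linear equation. Our goal is to prove this soliton resolution conjecture
for generic data in $\dot H^{-1/2,0}$. Some data must be excluded, since
there are solitary waves which are not lumps \cite{PS}.

We first recall what is known about this question. The rigorous
scattering theory of Zhou \cite{Zh} requires small data. So do the
asymptotic results of Hayashi and Naumkin \cite{HN}, of Harrop-Griffiths,
Ifrim and Tataru \cite{HIT} and of Donmazov, Liu and Perry \cite{DLP}, and
in these no lumps occur. Liu and Wei \cite{LW} proved that the lump is
orbitally stable. For large data, Mendez, Mu\~noz, Poblete and Pozo
\cite{MMPP} obtained decay along sequences of times in regions which
contain no lumps. Recently Chen \cite{Ch} proved scattering for large
localized solutions of KP-II, an equation without lumps. We know of no
earlier proof of resolution for an open set of KP-I data which produce a
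lump.

Our starting point is an idea from Brown's work \cite{Br} on the
Davey--Stewartson scattering map. He expands the map in a series and pairs
each term with a test function. This gives a multilinear form in which the
test function is evaluated at a linear combination of the other variables.
He then bounds these forms in the scale invariant norm, with constants that
can be summed. We carry this out for the scattering map of (\ref{kp}). In
place of fractional integration we use the halving argument of Christ and
Kiselev \cite{CK} (compare Lyons \cite{Ly}), and the series converges for
potentials of every size. Related estimates are the Schatten class bounds
of Frank, Lewin, Lieb and Seiringer \cite{FLLS} and Hadama's construction
\cite{Ha} of the propagator for potentials in the space we use.

We turn to the notation. Let $\hat u(\xi,y)=\int e^{-ix\xi}u\,dx$ and let
$\tilde u(\xi,\eta)$ be the Fourier transform in both variables. The space
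$X=\dot H^{-1/2,0}$ consists of the real distributions with
$$
\|u\|^2=\frac1{4\pi}\iint\frac{|\hat u(\xi,y)|^2}{|\xi|}\,d\xi\,dy<\infty,
$$
and $X_\C$ is its complexification. The real functions with
$\tilde u\in C_c^\infty(\{\xi\ne0\})$ form a dense subspace ${\cal S}_0$.
We write $\theta_b$ for translation by $b\in\R^2$, $\chi_I$ for
multiplication by the indicator of $\{y\in I\}$, and $\chi_{<y}$,
$\chi_{>y}$ when $I$ is a half line.

Let $E^\sigma$ be the space of real $u$ with
$(1+|\xi|+|\eta/\xi|)(1+|\xi|)^{\sigma-1}\tilde u\in L^2$. Ionescu, Kenig
and Tataru \cite[Theorem 1.1]{IKT} proved that data in
$E^\infty=\bigcap E^\sigma$ have a unique solution in $C(\R;E^\infty)$, and
that the solution map extends continuously from $E^1$ to $C([-T,T];E^1)$ for
each $T$. We call the resulting functions finite energy solutions. They
conserve mass and energy, and so are bounded in $E^1$.

The linear problem attached to (\ref{kp}) is $\psi_y=i(\psi_{xx}+u\psi)$.
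Put $D=-i\partial_x$ and $A_u(y)=e^{iyD^2}u(\cdot,y)e^{-iyD^2}$, an operator
on $L^2(\R)$. Let $U=U_u$ solve $U_y=iA_uU$, $U(-\infty)=1$. The scattering
operator is
\begin{equation}\label{series}
S(u)=U(+\infty)=1+\sum_{n\ge1}i^nS_n(u),\qquad
S_n(u)=\int_{y_1>\dots>y_n}A_u(y_1)\cdots A_u(y_n).
\end{equation}
For $p=(\xi,\zeta)$ we set
$$
y(p)=\zeta/\xi,\qquad f_u(p)=\hat u(\xi,y(p))/|\xi|,\qquad
W(p)=e^{i(\xi x+2\zeta D)}.
$$
Let $\A=\{u\in X_\C: f_u\in L^1\}$. For $u\in\A$ the function
$\|u(\cdot,y)\|_\infty$ is integrable, so (\ref{series}) converges in
operator norm. Its first term is described by a known identity, essentially
that of Ozawa and Tsutsumi \cite{OT}.

\begin{lemma}\label{born}
The map $S_1$ extends to a unitary map of $X_\C$ onto the Hilbert--Schmidt
class $\HS$, and takes $X$ onto the self-adjoint operators. We have
$S_1(u)=(2\pi)^{-1}\int f_u(p)W(p)\,dp$ and $\|f_u\|_2^2=4\pi\|u\|^2$. The
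maps $\theta_b$ and $e^{tL}$ become conjugation by
$R_b=e^{-ib_1D+ib_2D^2}$ and by $e^{4itD^3}$.
\end{lemma}

\begin{proof}
On the Fourier side, $S_1(u)$ has the kernel
$(2\pi)^{-1}\tilde u(k-l,l^2-k^2)$. The substitution
$(\xi,\eta)=(k-l,l^2-k^2)$ has Jacobian $2|\xi|$, and it turns the symbol
$\xi^3+3\eta^2/\xi$ of $-iL$ into $4(k^3-l^3)$. Finally,
$e^{iyD^2}e^{i\xi x}e^{-iyD^2}=W(\xi,\xi y)$ and $dp=|\xi|\,d\xi\,dy$.
\end{proof}

From now on we identify $u$ with $S_1(u)$. Thus $\|\cdot\|$ is also the
Hilbert--Schmidt norm, and $\chi_I$ and Fourier multipliers act on $\HS$.
Products of elements of $X_\C$ are operator products, except in $F(u)$ and
in differential equations in $x,y$. With $p\wedge p'=\xi\zeta'-\zeta\xi'$ we
have $W(p)W(p')=e^{-ip\wedge p'}W(p+p')$, and hence
\begin{equation}\label{twist}
f_{uv}(r)=\frac1{2\pi}\int f_u(p)f_v(r-p)e^{-ip\wedge r}\,dp.
\end{equation}

Here is the main result.

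\begin{theorem}\label{main}
There is an open dense set $\G\subset X$, with $\G\cap E^1$ dense in
$X\cap E^1$, which has the following property. If $u$ is a finite energy
solution of (\ref{kp}) and $u(0)\in\G$, then there are $N\ge0$, lumps
$Q_{\lambda_j,\gamma_j}$ with $\Re\lambda_1<\dots<\Re\lambda_N$, and
$v_\pm\in X\cap L^2$ such that
\begin{equation}\label{res}
u(t)-\sum_{j=1}^NQ_{\lambda_j,\gamma_j}(t)-e^{tL}v_\pm\longrightarrow0
\qquad\mbox{as }t\to\pm\infty
\end{equation}
in $X$ and in $L^2$. The lumps are the same for both signs. The quantities
$N$, $\lambda_j$, $\gamma_j$ and $v_\pm\in X$ depend continuously on
$u(0)\in X$.
\end{theorem}

The proof has four steps. We estimate the terms of (\ref{series}). We use
the estimates to build flows on $X$ which take solutions to solutions and
carry a generic potential to one with $S=1$. We show that a generic
potential with $S=1$ is a multi-lump. Finally, we show that the flows add
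only a free wave to a multi-lump. The flows are a form of the dressing
transformations of Zakharov and Shabat \cite{ZS} and Semenov-Tian-Shansky
\cite{STS}. The estimate we need is the following.

\begin{lemma}\label{multi}
There is a constant $C$ so that $\|S_n(u)\|\le C^n(n!)^{-1/4}\|u\|^n$ for
all $n\ge1$ and $u\in\A$.
\end{lemma}

The difficulty lies in the case $n=2$, which we treat first. Given a finite
measure on $\R$ without atoms, we may cut $\R$ into two intervals of equal
measure, cut each of these in the same way, and so on. We write $I^+$ and
$I^-$ for the upper and lower halves of an interval $I$ in this tree. Up to
a null set, $\{y>y'\}$ is the disjoint union of the sets $I^+\times I^-$.

\begin{lemma}\label{two}
For $u\in\A$ we have $\|S_2(u)\|\le C\|u\|^2$.
\end{lemma}

\begin{proof}
Consider the form
$$
\int_{p_1+p_2+p_3=0}f_1(p_1)f_2(p_2)f_3(p_3)e^{-ip_1\wedge p_2}\,dp_1dp_2.
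$$
By (\ref{twist}) and $\|uv\|\le\|u\|\|v\|$, it is at most
$C\prod\|f_j\|_2$. Put $y_j=y(p_j)$. If we pair $f_{S_2(u)}$ with a test
function, we obtain a multiple of this form with $f_1=f_2=f_u$ and the
restriction $y_1>y_2$. The integral converges absolutely. We must bound it
when $\|f_j\|_2=1$ for each $j$.

Divide the domain according to the signs of $\xi_1,\xi_2,\xi_3$. On each
piece two of these, $\xi_i$ and $\xi_j$, have the same sign. If $m$ is the
remaining index, then $y_m=(\xi_iy_i+\xi_jy_j)/(\xi_i+\xi_j)$ lies between
$y_i$ and $y_j$. Thus, after interchanging $i$ and $j$ if necessary, the
restriction reads $y_i>y_j$. Form the tree for the image of
$(|f_i|^2+|f_j|^2)\,dp$ under $p\mapsto y(p)$. If
$(y_i,y_j)\in I^+\times I^-$, then $y_m\in I$. The $2^\nu$ intervals of
generation $\nu$ therefore contribute at most
$$
C\sum_I\|\chi_{I^+}f_i\|_2\|\chi_{I^-}f_j\|_2\|\chi_If_m\|_2\le
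C2^{-\nu}2^{\nu/2},
$$
and we may sum in $\nu\geq0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{multi}]
Let $\|u\|=1$ and $n\ge3$, and suppose that $\|S_j(v)\|\le c_j\|v\|^j$ for
$j<n$. Form the tree for the measure $I\mapsto\|\chi_Iu\|^2$. We have
$$
S_n(\chi_Iu)=S_n(\chi_{I^+}u)+S_n(\chi_{I^-}u)+
\sum_{j=1}^{n-1}S_j(\chi_{I^+}u)S_{n-j}(\chi_{I^-}u).
$$
We iterate this identity. The sum of $S_n(\chi_Iu)$ over generation $\nu$
has operator norm at most $\sum_I(\int_I\|u\|_\infty dy)^n$, which tends to
zero. Summing the other terms, we find that we may take
$$
c_n=(2^{n/2}-2)^{-1}\sum_{j=1}^{n-1}c_jc_{n-j}.
$$
Since $\sum_j\binom nj^{1/4}\le n2^{n/4}\le2^{n/2}-2$ for large $n$, the
Lemma follows by induction.
\end{proof}

Thus $S$ extends to an entire map $X_\C\to1+\HS$, and each of its
derivatives is bounded on bounded sets. We denote derivatives of maps
between Banach spaces by primes. We have $S(\theta_bu)=R_bS(u)R_b^*$ and
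$S(u)=S(\chi_{>y}u)S(\chi_{<y}u)$. For real $u$, the operator $S(u)$ is
unitary, and we define
$$T(u)h=-iS(u)^*S'(u)h.$$
This operator maps $X$ to $X$. If $y_I$ is the left endpoint of $I$ and
$U(y)=S(\chi_{<y}u)$, then
\begin{equation}\label{prod}
T(u)\chi_Ih=U(y_I)^*\,[T(\chi_Iu)\chi_Ih]\,U(y_I).
\end{equation}
Cut $\R$ into at most $1+\|u\|^2$ intervals with $\|\chi_Iu\|\le1$. Then
(\ref{prod}) and the Cauchy--Schwarz inequality give
\begin{equation}\label{growth}
\|T(u)\|\le C(1+\|u\|).
\end{equation}

For real $u_1,u_2\in\A$ with propagators $U_1,U_2$, and $h\in\A$, put
$$
T(u_1,u_2)h=\int U_1^*A_hU_2\,dy,\qquad
\mu(I)=\int_I(\|u_1\|_\infty+\|u_2\|_\infty)\,dy.
$$
Note that $T(u,u)=T(u)$.

\begin{lemma}\label{tlem}
(a) The operator $T(u_1,u_2)$ is bounded on $\HS$. For any finite partition
of $\R$ into intervals, it differs from the Riemann sum
$h\mapsto\sum_IU_1(y_I)^*(\chi_Ih)U_2(y_I)$ by at most
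$(\sum\mu(I)^2)^{1/2}$ in norm.

(b) For $Z_0,h\in\HS$, the bounded solution of
$$Z(y)=Z_0+\chi_{<y}h+i\int_{-\infty}^y(A_{u_1}Z-ZA_{u_2})\,ds$$
is $Z(y)=U_1(y)[Z_0+T(u_1,u_2)\chi_{<y}h]U_2(y)^*$.

(c) If $G_1,G_2\in1+\HS$ and $I,I'$ are arcs with disjoint closures in the
circle $\R\cup\{\infty\}$, then $h\mapsto\chi_I[G_1(\chi_{I'}h)G_2]$ iscompact on $\HS$.
\end{lemma}

\begin{proof}
Integration by parts gives, with $h_s=\chi_{>s}\chi_Ih$,
\begin{equation}\label{parts}
T(u_1,u_2)\chi_Ih=U_1(y_I)^*(\chi_Ih)U_2(y_I)+
i\int_IU_1^*(h_sA_{u_2}-A_{u_1}h_s)U_2\,ds.
\end{equation}
The integral has norm at most $\mu(I)\|\chi_Ih\|$, which proves (a). Part
(b) follows by differentiation when $h\in\A$, and then by density. For (c),
write $G_j=1+K_j$ and note that $\chi_I\chi_{I'}=0$. The map
$h\mapsto K_1hK_2$ is compact. In the term $\chi_I[K_1\chi_{I'}h]$ we may
assume that $f_{K_1}$ is bounded with compact support. By (\ref{twist}), the
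kernel of this operator on $L^2(dp)$ is bounded, and it vanishes unless
$y(r)\in I$, $y(p)\in I'$ and $r-p$ is bounded. Such $(r,p)$ form a bounded
set, so the kernel is square integrable. The term with $K_2$ is similar.
\end{proof}

Next we bring in the equation. Let $Y$ be the space of $u$ with
$\partial_x^j\partial_y^mu\in X$ for $j\le3$ and $m\le1$. It embeds in
$L^2_yH^2_x\cap L^\infty_yH^2_x$, and
\begin{equation}\label{bil}
\|\partial_x(u_1u_2)\|\le C\|u_1\|_Y\|u_2\|_{L^2_yH^1_x}
\end{equation}
for the pointwise product. A sequence which is bounded in $Y$ and converges
in $X$ also converges in $L^2_yH^1_x$. Membership in $Y$ amounts to
differentiability of $b\mapsto\theta_bu$. By the chain rule, {\em a smooth
map which commutes with translations preserves $Y$}, with bounds depending
only on its first four derivatives.

Put $n(t,v)=e^{-tL}F(e^{tL}v)$. We call $u\in C(\R;X)$ a {\em regular
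solution} if it is locally bounded in $Y$ and $v=e^{-tL}u$ satisfies
$v_t=n(t,v)$ in $X$. Since $u_x$ is locally bounded in $L^\infty$, the usual
$L^2$ estimate for a difference shows that a regular solution is determined
by its data. By Duhamel's formula and (\ref{bil}), the solution with data in
$X\cap E^\infty$ is regular.

\begin{lemma}\label{lax}
Let $\Sigma(t,v)=e^{-4itD^3}S(e^{tL}v)e^{4itD^3}$. For $v\in Y$,
\begin{equation}\label{cons}
\Sigma(t,v)=S(v)-\int_0^t\Sigma'(s,v)n(s,v)\,ds.
\end{equation}
Hence regular solutions satisfy $S(u(t))=e^{4itD^3}S(u(0))e^{-4itD^3}$.
\end{lemma}

\begin{proof}
Let $u\in{\cal S}_0$, $H=\partial_x^2+u$ and
$B=4iD^3-6u\partial_x-3u_x+3i\partial_x^{-1}u_y$. The Lax identity is
$B_y+i[B,H]=i(Lu+F(u))$. Take $\psi=e^{-iyD^2}U\alpha$ and
$\phi=e^{-iyD^2}U\beta$ with $\alpha,\beta\in H^\infty(\R)$. Then
$\partial_y\langle B\psi,\phi\rangle=i\langle(Lu+F(u))\psi,\phi\rangle$.
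Since $u$ is a Schwartz function, $U\alpha$ and $U\beta$ converge in every
$H^m$ as $y\to\pm\infty$. Integration in $y$ gives
$S'(u)(Lu+F(u))=4i[D^3,S(u)]$ as forms on $H^\infty$. This proves
(\ref{cons}) for $v\in{\cal S}_0$, and both sides are continuous on $Y$. The
chain rule now shows that $\Sigma(t,v(t))$ is constant when $v_t=n(t,v)$.
\end{proof}

We now define the dressing flows. Let $J$ be the multiplier $i\sgn\xi$ and
put
$$V(a,u)=JT(u)^*a,\qquad a,u\in X.$$
Given $a\in C([0,1];X)$, we solve $\partial_su_s=V(a_s,u_s)$ and set
$\Delta_au_0=u_1$. By (\ref{growth}), the solution exists on all of $[0,1]$.
It depends smoothly on $(a,u_0)$, with derivatives bounded on bounded sets,
and the construction commutes with translations. The inverse of $\Delta_a$
is obtained by replacing $a_s$ with $-a_{1-s}$.

\begin{lemma}\label{dress}
If $u$ is a regular solution and $a\in C([0,1];Y)$, then
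$\Delta_{e^{tL}a}u(t)$ is a regular solution.
\end{lemma}

\begin{proof}
Put $w(t,v)=e^{-tL}V(e^{tL}a_s,e^{tL}v)$, suppressing $s$. This lies in $Y$
when $v$ does. Let
$\omega(h_1,h_2)=-\langle Jh_1,h_2\rangle=
\frac12\iint(\partial_x^{-1}h_1)h_2$. For $v,h,h_1,h_2\in Y$ we have
$$
\omega(w,h)=\langle a_s,-i\Sigma^*\Sigma'h\rangle,\qquad
\omega(n'h_1,h_2)=-\omega(h_1,n'h_2).
$$
Let $\delta$ denote $\partial_t$ plus the derivative in $v$ along $n$. By
(\ref{cons}), $\delta\Sigma=0$. Differentiating (\ref{cons}) in the
direction $h$ gives $\delta(\Sigma'h)=-\Sigma'n'h$. Therefore
$\omega(\delta w,h)=\omega(n'w,h)$. Since $Y$ is dense, $w$ is $C^1$ in $t$
for each $v\in Y$, and
\begin{equation}\label{sym}
w_t+w'n=n'w.
\end{equation}

Let $v(t,s)$ solve $v_s=w(t,v)$ with $v(t,0)=e^{-tL}u(t)$. It is continuous
in $X$ and locally bounded in $Y$. Fix $t$, write $v=v(t,s)$ and $n=n(t,v)$,
and put $e(s)=v(t+\epsilon,s)-v-\epsilon n$. By (\ref{bil}),
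$\partial_sn=n'w$. Thus
$$
\|\partial_se\|\le C\|e\|+
\|w(t+\epsilon,v+\epsilon n)-w(t,v)-\epsilon n'w\|.
$$
By (\ref{sym}), the last term is $o(\epsilon)$ for each $s$ and
$O(\epsilon)$ uniformly in $s$. Also $e(0)=o(\epsilon)$. Gronwall's
inequality gives $e(1)=o(\epsilon)$, which is the equation for $v(t,1)$.
\end{proof}

To see how the flows act on $S$, let $a_\pm$ be the part of $a$ with
$\pm\xi>0$ and let $\HS_\pm$ be the corresponding subspaces. They consist of
the operators whose kernels vanish unless $\pm(k-l)>0$. Such operators are
quasinilpotent, so $1+\HS_\pm$ are groups. Define
$$
\M=\{g\in X:S(g)=1\},\qquad
\G_0=\{u\in X:S(u)=K_+^{-1}K_-,\ K_\pm\in1+\HS_\pm\}.
$$
Let $\Pi_y$ be the operator on $\HS$ which multiplies $f$ by the indicator
of $\{\zeta<\xi y\}$. It commutes with left and right multiplication by
$A_u(y)$, since this operator is an integral of the $W(\xi,\xi y)$. Also
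$\Pi_{\pm\infty}a=a_\pm$, and $\Pi_y-\Pi_s=\sgn\xi\,\chi_{(s,y)}$ for $s<y$.
Hence, if $G\in L^1(\R;\HS)$, then
\begin{equation}\label{half}
\Pi_y\Big(a+\int_{-\infty}^yG\Big)=a_-+\int_{-\infty}^y\Pi_sG(s)\,ds+
\chi_{<y}\sgn\xi\Big(a+\int_\R\chi_{>s}G(s)\,ds\Big).
\end{equation}

\begin{lemma}\label{undress}
For $a,u\in X$ and $S=S(u)$,
\begin{equation}\label{action}
S'(u)V(a,u)=Sa_--(SaS^*)_+S.
\end{equation}
The set $\G_0$ is open. There is a smooth map $u\mapsto a(u)$ from $\G_0$ to
$C([0,1];X)$ such that $\Delta_{a(u)}$ takes $\M$ onto the level set of $S$
through $u$. It depends only on $S(u)$, vanishes on $\M$ and commutes with
translations.
\end{lemma}

\begin{proof}
By continuity we may assume $u\in\A$ in (\ref{action}). We have
$UaU^*=a+\int_{-\infty}^yG$ with $G=i[A_u,UaU^*]$. The adjoint of
(\ref{parts}) with $I=\R$ is $T(u)^*a=a+\int\chi_{>s}G\,ds$. By
(\ref{half}), $Z=\Pi_y(UaU^*)$ solves the equation of Lemma \ref{tlem}(b)
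with $u_1=u_2=u$, $Z_0=a_-$ and $h=-iV(a,u)$. Letting $y\to\infty$ gives
$(SaS^*)_+=S(a_--iT(u)V)S^*$, which is (\ref{action}).

Since $\HS=\HS_+\oplus\HS_-$, the map $(K_+,K_-)\mapsto K_+^{-1}K_-$ is
injective and has invertible derivative. So $\G_0$ is open and the factors
$K_\pm$ depend smoothly on $S(u)$. Put $K_s=1+s(K_--1)$,
$b_s=K_s^{-1}\partial_sK_s\in\HS_-$ and $a_s=b_s+b_s^*$. Start the flow at a
point of $\M$ and let $S_s=S(u_s)$. Define $\tilde K_s\in1+\HS_+$ by
$\partial_s\tilde K=\tilde K(S_sa_sS_s^*)_+$ and $\tilde K_0=1$. By
(\ref{action}), $\tilde K_sS_s$ and $K_s$ solve the same linear equation, so
$S_1=\tilde K_1^{-1}K_-$. Then $S_1S(u)^{-1}=\tilde K_1^{-1}K_+$ is a unitary
element of $1+\HS_+$. Its inverse lies in $1+\HS_+$ and in $1+\HS_-$, so it
equals 1. Thus $S_1=S(u)$. Since (\ref{action}) is a closed differential
equation for $S_s$, the backward flow takes the level set into $\M$.
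\end{proof}

Let $P_\kappa$ be the spectral projection of $D$ for $(-\infty,\kappa)$. The
factorization theorem of Gohberg and Krein \cite[Chapter IV]{GK} says that
$u\in\G_0$ exactly when $1+P_\kappa(S(u)-1)P_\kappa$ is invertible for all
$\kappa\in\R$. Let ${\cal C}=\partial_xC_c^\infty(\R^2;\R)$. This space is
dense in $X$ and in $X\cap E^1$.

\begin{lemma}\label{dense}
The set ${\cal C}\cap\G_0$ is dense in $X\cap E^1$.
\end{lemma}

\begin{proof}
Let $u\in{\cal C}$ and $S=S(u)$. The dimension of the kernel of
$1+P_\kappa(S-1)P_\kappa$ is upper semicontinuous in $(u,\kappa)$ and is zero
at $\kappa=\pm\infty$. Let $m>0$ be its maximum over $\kappa$. It suffices to
lower $m$ by an arbitrarily small perturbation in ${\cal C}$.

Suppose the maximum is attained at $\kappa_0$. Choose nonzero $\alpha,\beta$
in the range of $P_{\kappa_0}$ with
$P_{\kappa_0}S\alpha=P_{\kappa_0}S^*\beta=0$. If $h\in{\cal C}$ is supported
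above $u$ in the $y$ variable, then $S'(u)h=ihS$, and
$$
\langle S'(u)h\,\alpha,\beta\rangle=i\iint h\,\psi\bar\phi\,dx\,dy,\qquad
\psi=e^{-iyD^2}S\alpha,\quad\phi=e^{-iyD^2}\beta.
$$
For each $y$, the function $\psi\bar\phi$ is a product of two nonzero
functions in the Hardy space $H^2$. So it is nonzero, integrable and has
spectrum in $[0,\infty)$. No nonzero multiple of it has constant real part.
Hence the displayed functional maps these $h$ onto $\C$.

The set of such $\kappa_0$ is compact. Take $h$ in a finite dimensional
space ${\cal H}$ of functions as above. Conjugation by $e^{i\kappa x}$ turns
$P_\kappa$ into $P_0$ and replaces a potential $u$ by $u(x+2\kappa y,y)$.
After this conjugation our operator is $C^1$ in $(h,\kappa)$. Near
$(0,\kappa_0)$, its kernel has dimension $m$ only where an $m\times m$ Schur
complement vanishes. One entry of this matrix has the displayed functional
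as its derivative in $h$. By compactness we may choose ${\cal H}$ so that,
for small $h$, these points lie in finitely many $C^1$ submanifolds of
codimension two in ${\cal H}\times\R$. Their projections to ${\cal H}$ have
measure zero.
\end{proof}

We come to the study of $\M$. We will use the symmetry
$$u^\sharp(x,y)=y^{-2}u(x/y,-1/y),$$
for which $f_{u^\sharp}(\xi,\zeta)=f_u(\zeta,-\xi)$. This rotation of the $p$
plane is implemented on the $W(p)$ by a unitary operator, a rescaled Fourier
transform. Since $-1/y$ increases on each half line, $S(u^\sharp)$ is
unitarily equivalent to $S(\chi_{<0}u)S(\chi_{>0}u)$. Thus $\M$ is invariant
under $\sharp$, as well as under translations.

\begin{lemma}\label{mfd}
For $g\in\M$, the operator $T(g)$ is onto with finite dimensional kernel.
Near $g$, the set $\M$ is an analytic submanifold of $X$ of dimension
$\dim\ker T(g)$. Each $g\in\M$ is a real analytic function in
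$Y\cap E^\infty\cap\A$, and $\ker T(g,0)$ is finite dimensional. The
equation (\ref{kp}) defines a smooth flow $\Phi_t$ on $\M$, and its
solutions are smooth in $(t,x,y)$.
\end{lemma}

\begin{proof}
When $S=1$, (\ref{action}) reads $TJT^*=J$, so $T(g)$ is onto. Now let
$u_1,u_2\in\A$ be real with $\|S(u_j)-1\|\le1/100$. Choose a partition with
$\sum\mu(I)^2\le10^{-4}$. Apply the Riemann sum of Lemma \ref{tlem} to a
weakly null sequence of unit vectors $h$, and expand the square of the norm.
The diagonal terms add up to 1. The others are
$\langle\chi_Ih,G_1(\chi_{I'}h)G_2^*\rangle$ with
$G_j=U_j(y_I)U_j(y_{I'})^*$. If $I$ and $I'$ are not neighbors on the circle,
the term tends to zero by Lemma \ref{tlem}(c). If they are, then $G_j$ is
within $1/50$ of 1 in operator norm, and these terms add up to at most
$1/10$. Thus $\liminf\|T(u_1,u_2)h\|\ge1/2$. Every operator within $1/4$ of
$T(u_1,u_2)$ therefore has finite dimensional kernel. Taking $u_1=u_2$ close
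to $g$, we see that this applies to $T(g)$.

Choose $\ell_1,\dots,\ell_d\in{\cal S}_0$ which give coordinates on
$\ker T(g)$, and put $\ell(u)=(\langle u,\ell_j\rangle)_j$. Then
$u\mapsto(-i\log S(u),\ell(u))$ is an analytic diffeomorphism near $g$. So
$\M$ has an analytic parametrization $\varphi$ near $g$ with
$\ell(\varphi(c))=c$. For small $b$,
$\theta_b\varphi(c)=\varphi(\ell(\theta_b\varphi(c)))$. The right side is
analytic in $(b,c)$, since the $\tilde\ell_j$ have compact support. Hence
$g$ is real analytic, and every $\partial^\alpha\varphi(c)$ is smooth in $c$
with values in $X$. In particular $g\in Y$, so $\chi_{[-1,1]}g\in\A$. The
same holds for $g^\sharp$, and thus $g\in\A$. The first paragraph now
applies to $T(g,0)$.

By (\ref{cons}), $S(e^{tL}g)-1=O(t)$. Also $\ell(e^{tL}g-g)=O(t)$. It follows
that $\|e^{tL}g-g\|=O(t)$, so $Lg\in X$. Together with $\partial_x^jg\in X$
for all $j$, this gives $g\in E^\infty$ by the Cauchy--Schwarz inequality.
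The solution with data $g$ is thus regular, and it stays in $\M$ by Lemma
\ref{lax}. In our coordinates it solves the smooth system
$\dot c_j=-\langle\varphi(c),L\ell_j\rangle+
\langle F(\varphi(c)),\ell_j\rangle$.
\end{proof}

\begin{lemma}\label{rat}
If $g\in\M$ and $y_0\in\R$, then $g(\cdot,y_0)$ is a rational function which
vanishes at infinity.
\end{lemma}

\begin{proof}
By the symmetries of $\M$, it is enough to prove this for
$g^\sharp(\cdot,0)$. Let $\Gamma(y)=U_g(y)-1$. Then $\Gamma(+\infty)=0$ and
$\Gamma(y)=i\chi_{<y}g+i\int_{-\infty}^yA_g\Gamma\,ds$. For $\sigma>0$ put
$W_\sigma=W(0,\sigma)$. Right multiplication by $W_\sigma$ replaces
$f(\xi,\zeta)$ by $e^{-i\xi\sigma}f(\xi,\zeta-\sigma)$. The inequalities
$\zeta<\xi y$ and $(\zeta-\sigma)/\xi<y$ hold together exactly when $\xi>0$
and $\zeta/\xi<y$. Therefore
$\Pi_y[(\chi_{<y}g)W_\sigma]=\chi_{<y}(gW_\sigma)_+$. By (\ref{half}),
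$Z=\Pi_y(\Gamma W_\sigma)$ solves the equation of Lemma \ref{tlem}(b) with
$u_1=g$, $u_2=0$, $Z_0=0$ and $h$ equal to
$$
h_\sigma=i(gW_\sigma)_++i\sgn\xi\int\chi_{>s}[A_g(s)\Gamma(s)W_\sigma]\,ds.
$$
Since $Z(+\infty)=0$, each $h_\sigma$ lies in the finite dimensional space
$\ker T(g,0)$.

Suppose that $\sum c_jh_{\sigma_j}=0$. For $s<-R$ we have
$$\|\Gamma(s)\|\le C\|\chi_{<-R}g\|=C\|\chi_{(0,1/R)}g^\sharp\|\le
CR^{-1/2},$$
because $g^\sharp\in Y$. As $\|g(\cdot,s)\|_\infty$ is integrable, we obtain
$\|\chi_{<-R}\sum c_j(gW_{\sigma_j})_+\|=o(R^{-1/2})$. That is,
$$
R\iint_{0<\xi<-\zeta/R}\Big|\sum c_je^{-i\xi\sigma_j}
f_g(\xi,\zeta-\sigma_j)\Big|^2d\xi\,d\zeta\longrightarrow0.
$$
Put $m(k)=\widehat{g^\sharp}(k,0)/k$ for $k>0$. We have
$f_g(\xi,\zeta)=\widehat{g^\sharp}(-\zeta,-\xi/\zeta)/|\zeta|$. Since
$\partial_yg^\sharp\in X$, this tends to $m(-\zeta)$ in
$L^2_{\rm loc}(-\infty,0)$ as $\xi\to0$. Hence $\sum c_jm(k+\sigma_j)=0$ for
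$k>0$.

The translates $m(\cdot+\sigma)$ thus span a finite dimensional subspace of
$L^2(0,\infty)$ which is invariant under the shift semigroup. So $m$ is a
finite sum of polynomials times decaying exponentials. Since $g^\sharp$ is
real, Fourier inversion gives the Lemma.
\end{proof}

We now recall the $N$-lump solutions of \cite{MZBIM}. Let
$\lambda_1,\dots,\lambda_N$ be distinct points of the upper half plane and
let $\gamma_j\in\C$. Put $\lambda_{N+j}=\bar\lambda_j$ and
$\gamma_{N+j}=\bar\gamma_j$. Then
\begin{equation}\label{nlump}
g=2\partial_x^2\log\det\Theta,\qquad
\Theta_{jj}=x-2\lambda_jy+12\lambda_j^2t-\gamma_j,\quad
\Theta_{jk}=\frac i{\lambda_j-\lambda_k}\ \ (j\ne k)
\end{equation}
is a real solution of KP-I, where $\Theta$ is a $2N\times2N$ matrix. Let
$\LL_N$ be the set of the functions $g(0)$ with
$\Re\lambda_1<\dots<\Re\lambda_N$, and let $\LL_0=\{0\}$. The parameters
range over a connected open subset of $\R^{4N}$. We abbreviate
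$Q_{\lambda_j,\gamma_j}$ to $Q_j$.

We will use the following observation. Let $\tau(x,y)$ be a real polynomial
of degree $2N$ with $|\tau|\ge c(1+|x|+|y|)^{2N}$. This condition is open in
the coefficients. Then $2\partial_x^2\log\tau$ lies in $Y$ and depends
continuously on $\tau$ in $X$. This follows by dominated convergence from
$\|\phi_x\|^2\le C\int\|\phi\|_{L^2_x}\|\phi_x\|_{L^2_x}\,dy$, applied to
$\phi=\tau_x/\tau$, its derivatives and differences.

\begin{lemma}\label{lumps}
The parametrization of $\LL_N$ is continuous and injective, and
$\LL_N\subset\M$. If $g(0)\in\LL_N$, then $g$ is a regular solution and
$g(t)-\sum Q_j(t)\to0$ in $X$ as $t\to\pm\infty$. If $d_N$ is the dimension
of the component of $\M$ containing $\LL_N$, then $d_N=Nd_1$.
\end{lemma}

\begin{proof}
In $N\times N$ blocks,
$\Theta=\left(\begin{smallmatrix}A&K\\-\bar K&A^*\end{smallmatrix}\right)$,
where $K_{jk}=i/(\lambda_j-\bar\lambda_k)$ is positive definite. The real
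part of the inner product of $\Theta(\alpha,\beta)$ with $(\beta,-\alpha)$ is
$\langle K\beta,\beta\rangle+\langle\bar K\alpha,\alpha\rangle$. So
$\Theta^{-1}$ is bounded uniformly in $(t,x,y)$. The observation above
applies to $\det\Theta$ and gives continuity and regularity. The function
$g(0)$ determines $\det\Theta$ at $t=0$, and the terms of degrees $2N$ and
$2N-1$ determine the parameters.

Write $\Theta=\Theta_0+\Theta_1$, where $\Theta_0$ consists of the $2\times2$
blocks with indices $j,N+j$, and $\Theta_1$ is constant. Let $r_j$ be one
plus the distance to the center of $Q_j(t)$. Then
$$
\Theta^{-1}-\Theta_0^{-1}=
-(1-\Theta^{-1}\Theta_1)\Theta_0^{-1}\Theta_1\Theta_0^{-1}
=O\Big(\sum_{j\ne k}r_j^{-1}r_k^{-1}\Big).
$$
The same bound holds for the $x$ derivative, and it tends to zero in $L^2$.
Since $g-\sum Q_j=2\partial_x{\rm tr}(\Theta^{-1}-\Theta_0^{-1})$, this
difference tends to zero in $X$.

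A single lump is a travelling wave. By Lemma \ref{lax}, $S(Q_j(0))-1$
commutes with $e^{itq(D)}$ for a real cubic polynomial $q$. These operators
tend weakly to zero, so the compact operator $S(Q_j(0))-1$ vanishes. Now
consider the windows
\begin{equation}\label{win}
I_j(t)=\{y:|y-12t\Re\lambda_j|<|t|^{1/2}\}.
\end{equation}
They are disjoint for large $|t|$, and $Q_j(t)=\chi_{I_j}Q_j(t)+o(1)$. Hence
$S(g(t))=1+o(1)$. But $\|S(g(t))-1\|$ is constant, so $g(0)\in\M$.

Let $T_j=T(Q_j(t))$. By (\ref{prod}) and $S(Q_j(t))=1$, we have in norm
$$
T_j-1=(T_j-1)\chi_{I_j}+o(1),\qquad T(g(t))-1=\sum_j(T_j-1)+o(1).
$$
We claim that $\chi_{\{|y|>R\}}(T(Q)-1)\to0$ in norm as $R\to\infty$, for a
fixed lump profile $Q$. To see this, approximate $T(Q)$ by a Riemann sum. The
two unbounded intervals contribute little, since $U_Q(\pm\infty)=1$. For
large $R_0$, the other intervals give a compact operator after multiplication
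by $\chi_{\{|y|>R_0\}}$, by Lemma \ref{tlem}(c). This proves the claim. It
follows that $(T_i-1)(T_j-1)=o(1)$ for $i\ne j$, and so
$T(g(t))=T_1\cdots T_N+o(1)$. Each $T_j$ is unitarily equivalent to a fixed
surjection with kernel of dimension $d_1$. The product has kernel of
dimension $Nd_1$ and a right inverse bounded independently of $t$. Therefore
$\dim\ker T(g(t))=Nd_1$ for large $t$.
\end{proof}

The next proof uses Krichever's observation \cite{Kr} that the poles of a
rational solution move as Calogero--Moser particles.

\begin{lemma}\label{generic}
Each $\LL_N$ is open in $\M$, and their union is dense in $\M$.
\end{lemma}

\begin{proof}
Let $g(t)=\Phi_tg(0)$ be a solution in $\M$. The sets of $(t,y)$ where
$g(t,\cdot,y)$ has degree at most $m$ are closed. By Lemma \ref{rat} and
Baire's theorem, every open set of $(t,y)$ contains a smaller one on which
the degree is constant. There the numerator and the monic denominator are
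smooth in $(t,y)$, since they are the unique solution of a linear system. On
a still smaller open set, the poles $z_j$ are smooth and have constant order.

Substitute the Laurent series $g=\sum a_k(x-z_j)^k$ into
$g_{xt}+3(g^2)_{xx}+g_{xxxx}=3g_{yy}$. The most singular terms force a double
pole with $a_{-2}=-2$. The terms of order $-5$ give $a_{-1}=0$, and those of
order $-3$ give $\partial_y^2z_j=2a_1$. Hence
$$
g=-2\sum_j(x-z_j)^{-2},\qquad
\partial_y^2z_j=8\sum_{k\ne j}(z_j-z_k)^{-3}.
$$
The poles are not real and occur in conjugate pairs. Let their number be
$2N$. Fix a rational point $(t_0,y_0)$ in our open set. At this point put
$Z={\rm diag}(z_j)$, $\Lambda_{jj}=\partial_yz_j/2$ and
$\Lambda_{jk}=i/(z_j-z_k)$ for $j\neq k$. By the formula of Olshanetsky and
Perelomov \cite{OP}, the solution of the system for the $z_j$ is given by the
eigenvalues of $Z+2(y-y_0)\Lambda$. Thus
\begin{equation}\label{cm}
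g(t_0)=2\partial_x^2\log\tau,\qquad\tau=\det(x-Z-2(y-y_0)\Lambda),
\end{equation}
for $y$ near $y_0$, and then for all $y$ by analyticity. Since $g(t_0)$ is
bounded, $\tau$ has no real zeros. Since
$g(t_0)^\sharp=2\partial_x^2\log\det(x-y(Z-2y_0\Lambda)+2\Lambda)$ is
bounded, we see on letting $y\to0$ that $\Lambda$ has no real eigenvalues.
Hence $|\tau|\ge c(1+|x|+|y|)^{2N}$.

Now regard the pairs $(z_j,\Lambda_{jj})$ with $\Im z_j>0$ as parameters, the
other $N$ pairs being their conjugates. Then $\tau$ is real, because the
conjugate matrices are obtained by transposing and permuting the indices.
Let ${\cal O}_N\subset\R^{4N}$ be the open set where the $z_j$ are distinct
and the lower bound for $\tau$ holds. The formula (\ref{cm}) defines a
continuous, locally injective map $\iota_{y_0}:{\cal O}_N\to X$. The
discriminant of $\Lambda$ is a nonzero rational function of the $4N$ complex
quantities $z_j,\Lambda_{jj}$. So $\Lambda$ has simple spectrum on a dense
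subset of ${\cal O}_N$. In this case we diagonalize $\Lambda$. The matrix
$[Z,\Lambda]+i$ has rank one and its diagonal entries are $i$. After scaling
the eigenvectors, all its entries are $i$, and $\tau$ has the form
(\ref{nlump}). The conjugation symmetry of the $(\lambda_j,\gamma_j)$ holds
because $\tau$ is real. A further small change makes the $\Re\lambda_j$,
$j\le N$, distinct. Thus $\iota_{y_0}({\cal O}_N)$ lies in the closure of
$\LL_N$. Since $t_0$ may be taken arbitrarily small, $\bigcup\LL_N$ is dense
in $\M$.

By invariance of domain, $d_1\ge4$. The component of $\M$ which contains
$\LL_1$ is covered by countably many compact sets
$\Phi_{-t_0}\iota_{y_0}(\beta)$, where $\beta\subset{\cal O}_N$ is a closed
ball on which $\iota_{y_0}$ is injective. By Baire's theorem, one of them has
an interior point in this component. For the corresponding $N$ we have
$d_1\le4N$, and $\LL_N$ lies in the same component. So $d_1=d_N=Nd_1$, which
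forces $N=1$ and $d_1=4$. Hence $d_N=4N$ for every $N$, and $\LL_N$ is open
by invariance of domain.
\end{proof}

The last Lemma says that the dressing flows do not feel the lumps at large
times.

\begin{lemma}\label{asym}
Let $g(0)\in\LL_N$ and $a,v\in X$. The limits
$$
V_\pm(a,v)=\lim_{t\to\pm\infty}e^{-tL}V(e^{tL}a,\,g(t)+e^{tL}v)
$$
exist in $X$ and do not depend on $g$.
\end{lemma}

\begin{proof}
We take $t\to+\infty$; the other case is the same. Since $T$ is Lipschitz on
bounded sets, we may assume that $v\in{\cal S}_0$ and replace $g$ by
$\sum Q_j$. Let $u^0=e^{tL}v$, with propagator $U^0$. The Hessian of
$\xi^3+3\eta^2/\xi$ has determinant 36. By stationary phase $|u^0|\le C/t$,
and $|u^0|\le Cy^{-2}$ for $|y|\ge C_0t$. We may therefore partition $\R$ at
points $\sigma_1t<\dots<\sigma_mt$, with the $\sigma_i$ fixed, so that
$\sum\mu(I)^2$ is as small as we like for all large $t$. Moreover,
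$e^{-tL}ye^{tL}=y-6t\eta/\xi$. Hence $e^{-tL}\chi_{<\sigma t}e^{tL}$ converges
strongly to the multiplier which is the indicator of $\{-6\eta/\xi<\sigma\}$.

For an interval $I=(y,y')$, the equation for $U^0$ and the Lipschitz bound
for $S$ give
$$
U^0(y')=(1+i\chi_Iu^0)U^0(y)+O(\mu(I)\|\chi_Iu^0\|)
$$
in $\HS$. The factor $1+i\chi_Iu^0$ has operator norm at most $e^{\mu(I)}$.
So $U^0(\sigma t)$ is approximated, uniformly for large $t$, by a product of
a fixed number of these factors. It follows that
$e^{-4itD^3}U^0(\sigma t)e^{4itD^3}$ converges in $1+\HS$ for each $\sigma$.
By Lemma \ref{tlem}(a), $T(u^0)^*h$ is approximated by
$\sum\chi_I[U^0(y_I)hU^0(y_I)^*]$. This proves that the limit exists when
$g=0$.

Now let $u=u^0+\sum Q_j(t)$, with propagator $U$, and let $h=e^{tL}a$. We
claim that
\begin{equation}\label{sup}
\sup_y\|U(y)hU(y)^*-U^0(y)hU^0(y)^*\|\longrightarrow0.
\end{equation}
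For the windows (\ref{win}) we have $\|\chi_{I_j}u^0\|\to0$, and
$S(Q_j(t))=1$. Hence $U(y)=U^0(y)+o(1)$ outside the windows. In $I_j$, with
center $y_j$, we have $U^0(y)=U^0(y_j)+o(1)$ and
$U(y)=U_{Q_j(t)}(y)U^0(y_j)+o(1)$. By the previous paragraph,
$U^0(y_j)hU^0(y_j)^*=e^{4itD^3}ce^{-4itD^3}+o(1)$ for a fixed $c\in X$. Also
$U_{Q_j(t)}(y)-1=R_{tb}KR_{tb}^*$, where $b$ is the velocity of $Q_j$ and $K$
ranges over a fixed compact subset of $\HS$. Since $R_{tb}^*e^{4itD^3}$ tends
weakly to zero, $\|KR_{tb}^*e^{4itD^3}c\|\to0$ uniformly in $K$. This proves
(\ref{sup}).

Finally, $\int(\|u\|_\infty+\|u^0\|_\infty)\,dy$ is bounded in $t$. Cut $\R$
into $m$ intervals which share this integral equally. Lemma \ref{tlem}(a) and
(\ref{sup}) give
$\|T(u)^*h-T(u^0)^*h\|\le Cm^{-1/2}+m^{1/2}o(1)$. Let $t\to\infty$ and then
$m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $u\in\G_0$ put $\rho(u)=\Delta_{a(u)}^{-1}u$. By Lemma \ref{undress},
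$\rho$ is a smooth map of $\G_0$ into $\M$. It is a submersion, because
$\rho\circ\Delta_{a(u)}$ is the identity on $\M$. We define
$$\G=\rho^{-1}\Big(\bigcup_N\LL_N\Big).$$
This set is open by Lemma \ref{generic}. Given $u\in{\cal C}\cap\G_0$, choose
a finite dimensional subspace ${\cal H}\subset{\cal C}$ which $\rho'(u)$ maps
onto the tangent space of $\M$. The restriction of $\rho$ to $u+{\cal H}$ is
open near $u$. By Lemma \ref{generic}, $u$ is then a limit of points of
$\G\cap(u+{\cal H})$. With Lemma \ref{dense}, this proves both density
statements.

Let $u$ be a finite energy solution with $u(0)\in\G$. Put $a=a(u(0))$ and let
$g$ be the $N$-lump solution with $g(0)=\rho(u(0))$. We claim that
\begin{equation}\label{formula}
u(t)=\Delta_{e^{tL}a}\,g(t).
\end{equation}
If $u(0)\in{\cal S}_0$, then $u$ is regular. Also $a\in C([0,1];Y)$, since
$a(\cdot)$ is smooth and commutes with translations. By Lemma \ref{dress},
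$\Delta_{e^{tL}a}g(t)$ is a regular solution with the same data as $u$, and
(\ref{formula}) follows. In general we approximate $u(0)$ in $X\cap E^1$ by
elements of ${\cal S}_0$. The left side of (\ref{formula}) converges in $E^1$
and the right side converges in $X$.

The fields $V_\pm$ are linear in $a$. As pointwise limits, they are Lipschitz
on bounded sets and satisfy $\|V_\pm(a,v)\|\le C(1+\|v\|)\|a\|$. Let $v_s$
solve $\partial_sv_s=V_\pm(a_s,v_s)$ with $v_0=0$, and put $v_\pm=v_1$. The
path $g(t)+e^{tL}v_s$ starts at $g(t)$. It solves the differential equation
which defines $\Delta_{e^{tL}a}$, up to an error of norm
$$
\|e^{-tL}V(e^{tL}a_s,g(t)+e^{tL}v_s)-V_\pm(a_s,v_s)\|.
$$
This is bounded, and by Lemma \ref{asym} it tends to zero for each $s$. Since
$g(t)$ is bounded in $X$, Gronwall's inequality and (\ref{formula}) give
$u(t)-g(t)-e^{tL}v_\pm\to0$ in $X$. Lemma \ref{lumps} now yields (\ref{res})
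in $X$.

The solution and the lumps are bounded in $L^2_yH^1_x$. So $v_\pm$ lies in
this space, the left side of (\ref{res}) is bounded there, and convergence in
$L^2$ follows by interpolation. Finally, $a$ and $\rho$ are continuous, the
$\LL_N$ are disjoint open subsets of $\M$, and their parametrizations are
homeomorphisms by invariance of domain. This gives the continuous dependence.
\end{proof}

As an application, we obtain the asymptotic stability of the lump, and of
the $N$-lump solutions whose lumps have distinct transverse velocities. It
is enough to note that $a(g)=0$ for $g\in\LL_N$. Thus $g\in\G$ and the free
waves belonging to $g$ vanish, and we may use the continuity in Theorem
\ref{main}.

\begin{corollary}
Let $N\ge1$, $g\in\LL_N$ and $\epsilon>0$. There is $\delta>0$ such that
every finite energy solution with $\|u(0)-g\|<\delta$ satisfies (\ref{res})
with exactly $N$ lumps. The parameters $\lambda_j,\gamma_j$ are within
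$\epsilon$ of those of $g$, and $\|v_\pm\|<\epsilon$.
\end{corollary}

Our argument leaves three questions open.
\begin{enumerate}
\item How do solutions with data outside $\G$ behave? When $u(0)\in\G_0$,
the proof of (\ref{formula}) still shows that $u$ is obtained by dressing a
solution in $\M$. When $S(u(0))$ has no triangular factorization, we have no
description of $u(t)$.

\item Is there a version of (\ref{res}) for finite energy data which are not
in $X$? For KP-II, Chen \cite{Ch} has examples of finite energy solutions
which do not scatter in $L^2$.

\item Does (\ref{res}) hold in the norm of $E^1$?
\end{enumerate}

\smallskip\noindent AMS subject classification: 35Q53, 35B40, 37K15, 37K40

\smallskip\noindent Keywords: Kadomtsev--Petviashvili equation, soliton
resolution, lumps, multilinear estimates

\end{document}
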